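\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Irreducibility and phase retrieval for convex polytopes]{The Fourier--Laplace transform of a directly indecomposable convex polytope is irreducible}
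\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B10; Secondary 32A15, 52A22, 52B11, 60D05}
\keywords{Covariogram, cross covariogram, entire function, exponential polynomial, null variety, phase retrieval}

\begin{abstract}
The covariogram of a set $X\subset\R^n$ records the volume of the overlap of $X$ with each of its translates. It carries the same information as the modulus of the Fourier transform of $1_X$, and ambiguities in recovering $X$ come from factorizations of this transform in $\C^n$. We prove that the transform of a convex polytope of dimension $n\geq2$ is an irreducible entire function, unless the polytope is a direct sum. It follows that, in every dimension, the modulus of the Fourier transform determines a convex polytope among all compactly supported distributions, up to a unimodular constant, a translation and reflections of its direct summands. We also solve the cross covariogram problem and Kobayashi's null variety problem for convex polytopes of any dimension. A separate argument shows that the covariogram determines every planar convex body among all measurable sets.
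\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset\R^n$ be a set of finite Lebesgue measure $\la_n(X)$. Its \emph{covariogram} is
\[
g_X(x)=\la_n(X\cap(X+x)),\qquad x\in\R^n.
\]
Since $g_X=1_X\ast1_{-X}$, to know $g_X$ is to know the modulus of the Fourier transform $\widehat{1_X}$ on $\R^n$. Recovering $X$ from $g_X$ is thus a \emph{phase retrieval problem}. It arises in diffraction, for instance when one looks for the window of a quasicrystal~\cite{BG}. The data cannot detect translations or reflections (in a point), and Matheron~\cite{M} asked whether these are the only ambiguities within the class of convex bodies.

The answer is positive in the plane, by Averkov and Bianchi~\cite{AB}. In $\R^3$ it was proved for polytopes by Bianchi~\cite{B3} and, very recently, for all convex bodies by Liu, Lu, Sun and Yang~\cite{LLSY}. For $n\geq4$ it is negative, because $K\times L$ and $K\times(-L)$ have the same covariogram~\cite{B1}. For this reason~\cite{B3} restricts the question on polytopes to the \emph{directly indecomposable} ones, those which are not affine images of Cartesian products. Positive results for $n\geq4$ cover centrally symmetric bodies, simplicial polytopes in general position~\cite{GSW} and smooth positively curved bodies~\cite{B5}; see the survey~\cite{B6}.

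Apart from the centrally symmetric case, these results compare a convex body only with other convex bodies. In an experiment, however, convexity of the unknown object is an additional assumption, which one would like to read in the data. For arbitrary competitors, uniqueness depends on the entire function
\[
F_K(\xi)=\int_Ke^{\xi\cdot x}\,dx,\qquad\xi\in\C^n,
\]
the \emph{Fourier--Laplace transform} of $K$. An entire function with zeros is \emph{irreducible} if it is not the product of two entire functions which both have zeros. It has been known since the work of Barakat and Newsam~\cite{BN} and of Sanz and Huang~\cite{SH} that irreducibility implies uniqueness in phase retrieval. This led Bianchi~\cite[Problem~3]{B5} to the following question.

\smallskip
\textbf{Irreducibility problem.} \emph{Which geometric conditions on a convex body $K$ guarantee that $F_K$ is irreducible?}
\smallskip

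The question is left open in~\cite{B5}, where it is observed that the study of quadratic polynomial factors already contains the Pompeiu problem. The transform of a direct sum is reducible, and so is that of a ball. Our main result solves the problem for polytopes.

\begin{theorem}\label{main}
Let $P\subset\R^n$, $n\geq2$, be a convex polytope with non-empty interior. Then $F_P$ is irreducible if and only if $P$ is directly indecomposable.
\end{theorem}

In particular, if $P$ is directly indecomposable and $1_P$ is the convolution of two compactly supported distributions, then one of them is a multiple of a Dirac mass. The theorem also describes all solutions of the phase retrieval problem, with no assumption of convexity, positivity or regularity on the unknown.

\begin{theorem}\label{phase}
Let $P\subset\R^n$ be a convex polytope with non-empty interior, with directly indecomposable summands $P_1,\dots,P_s$. A compactly supported complex distribution $f$ satisfies $|\widehat f|=|\widehat{1_P}|$ on a non-empty open subset of $\R^n$ if and only if $f=c\,1_{P'}$, where $|c|=1$ and $P'$ is a translate of $(\pm P_1)\oplus\dots\oplus(\pm P_s)$, for some choice of the signs. In particular, up to null sets, these $P'$ are the only measurable sets with covariogram $g_P$.
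\end{theorem}

The \emph{cross covariogram} of two convex bodies is $g_{K,L}(x)=\la_n(K\cap(L+x))$. Gardner and Vol\v{c}i\v{c} asked whether it determines both bodies; see~\cite{B3}, where this problem is an essential step. It has been solved for polygons~\cite{B4} and for smooth positively curved planar bodies~\cite{B5}. Theorem~\ref{main} settles it for polytopes of any dimension.

\begin{theorem}\label{cross}
Let $K,L,K',L'\subset\R^n$ be convex bodies, with $K$ and $L$ polytopes. Then $g_{K,L}=g_{K',L'}$ if and only if the following conditions hold:
\begin{enumerate}
\item $K-L=K'-L'$ and $\la_n(K)\la_n(L)=\la_n(K')\la_n(L')$;
\item the directly indecomposable summands of $K$ and $-L$, listed together, coincide with those of $K'$ and $-L'$, up to order and translations.
\end{enumerate}
If $K$ and $L$ are directly indecomposable, this means that $(K',L')$ equals $(K+x,L+x)$ or $(-L+x,-K+x)$, for some $x\in\R^n$.
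\end{theorem}

This explains the exceptional pairs of parallelograms found in~\cite{B4}: they come from redistributing four segments while preserving the product of the areas.

Kobayashi asked whether the zero set of $F_K$ determines $K$, and proved that it does among smooth positively curved planar bodies; see~\cite{Ko} and~\cite[Problem~2]{B5}. The first assertion below answers his question for polytopes. The second one strengthens the theorem of Goodey, Schneider and Weil~\cite{GSW} that most convex bodies are determined, among convex bodies, by their covariogram.

\begin{corollary}\label{cor}
Let $n\geq2$.
\begin{enumerate}
\item If $K,P\subset\R^n$ are convex bodies, $P$ is a polytope, and $F_K$ and $F_P$ have the same zero set, then $K$ is a translate of $P$.
\item For most convex bodies $K\subset\R^n$, in the sense of Baire category, $F_K$ is irreducible. For these bodies $|\widehat{1_K}|$ determines $1_K$ among compactly supported distributions, up to translations, reflections and unimodular constants.
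\end{enumerate}
\end{corollary}

In the plane, when the competitors are sets, we can treat all convex bodies. Benassi, Bianchi and D'Ercole~\cite{BBD} proved the next result for sets bounded by finitely many disjoint polygonal curves, and for compact sets which are the closure of an interior having at most two components.

\begin{theorem}\label{plane}
Let $K\subset\R^2$ be a convex body and let $X\subset\R^2$ be measurable, with $g_X=g_K$. Then, up to a null set, $X$ is a translate of $K$ or of $-K$.
\end{theorem}

We do not know whether a set with the covariogram of an arbitrary convex body in $\R^n$, $n\geq3$, must be convex.

Let us describe the proof of Theorem~\ref{main}. Near infinity, in the real directions normal to an edge of $P$, the zero set of $F_P$ consists of a sequence of sheets. A factorization $F_P=AB$ colours each sheet with $A$ or $B$. Section~\ref{sec_edges} shows that a factor which owns only finitely many sheets has no zeros. Section~\ref{sec_polygons} treats polygons. In Section~\ref{sec_alg} we prove that each edge has essentially one colour, and that a colouring which uses both colours produces a factorization into exponential polynomials. In Section~\ref{sec_split} we dilate one of the two factors and apply a version of the formula which gives the volume as a sum over the facets. All the terms turn out to be non-negative, and this forces $P$ to be a direct sum. Section~\ref{sec_main} contains the conclusion and the applications, and Section~\ref{sec_plane} the proof of Theorem~\ref{plane}.

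The factorization of exponential sums within their own ring goes back to Ritt~\cite{Ri}; here the factors are arbitrary entire functions. Detecting the components of a variety at infinity is a familiar strategy for Bloch varieties~\cite{KT}. Brion's formula has been used to exclude particular curves and hypersurfaces from the zero set of $F_P$ in~\cite{En,KS}. Factorizations of $F_K$ are also the starting point of~\cite{LLSY}, where they are used in a different way.

\section{Definitions, notations and preliminaries}\label{sec_def}

We denote by $\xi\cdot\zeta$ the bilinear scalar product of $\C^n$ and by $\cH^k$ the $k$-dimensional Hausdorff measure. The \emph{tube} over $U\subset\R^n$ is $U+i\R^n$.

\textit{Convex sets.} Our reference is~\cite{Sc}. For a compact convex set $K$, $h_K$ is the support function, $DK=K-K$, and $K_\eta=\{x\in K:\eta\cdot x=h_K(\eta)\}$; in particular $K_0=K$. We have $(K+L)_\eta=K_\eta+L_\eta$. We write $K\oplus L$ for $K+L$ when $\dim(K+L)=\dim K+\dim L$. A set is directly indecomposable if it is not of this form with $\dim K,\dim L>0$. Every convex body is a direct sum of directly indecomposable sets, which are unique up to order and translations. A \emph{prism} is a polytope having a segment as a direct summand. When $\dim K<n$, the integral defining $F_K$ is taken with respect to $\cH^{\dim K}$. Thus $F_{K\oplus L}$ is a positive multiple of $F_KF_L$.

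\textit{Polytopes.} Throughout, $P\subset\R^n$ is a convex polytope with non-empty interior and $F=F_P$. The normal cone at a face $G$ is $N(P,G)$, and $\cone(P,v)$ is the cone generated by $P-v$. Brion's formula (see~\cite{Br,Ba}) states that
\begin{equation}\label{brion}
F(\xi)=\sum_{v\text{ vertex of }P}R_v(\xi)\,e^{\xi\cdot v},
\end{equation}
where $R_v$ is the rational function which equals $\int_{\cone(P,v)}e^{\xi\cdot x}dx$ on $\inte N(P,v)$. It is a linear combination of fractions $1/\prod_{i=1}^n(\xi\cdot e_i)$, with $e_1,\dots,e_n$ linearly independent edge vectors of $P$. We call $\xi\in\C^n$ \emph{regular} if $\xi\cdot e\neq0$ for each edge vector $e$ and $R_v(\xi)\neq0$ for each vertex $v$.

Given $e\in\R^n\setminus\{0\}$, choose linear coordinates $(y,t)\in\R^{n-1}\times\R$ with $e=(0,1)$, and write
\begin{equation}\label{graphs}
P=\{(y,t):y\in Q,\ \varphi(y)\leq t\leq\psi(y)\},
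\end{equation}
with $\varphi$ convex and $\psi$ concave. If $\psi-\varphi$ is constant, then both functions are affine and $P$ is a prism. An edge $[v,v+e]$ of $P$ lies over a vertex $y_0$ of $Q$. If $\varphi'(y)$ and $\psi'(y)$ are the derivatives at $y_0$ in direction $y$, then, for $\eta\in\inte N(Q,y_0)$ and small $z\in\C$,
\begin{equation}\label{edgeR}
\begin{aligned}
-zR_v(\eta,z)&=\int_{\cone(Q,y_0)}e^{\eta\cdot y+z\varphi'(y)}dy,\\
zR_{v+e}(\eta,z)&=\int_{\cone(Q,y_0)}e^{\eta\cdot y+z\psi'(y)}dy.
\end{aligned}
\end{equation}

\textit{Entire functions.} We write $\dv H$ for the zero divisor of $H$, and call a zero \emph{simple} if $\nabla H\neq0$ there. We use four standard facts.

(F1) Every non-negative divisor in $\C^n$ is the divisor of an entire function. Hence $H$ is irreducible exactly when $\dv H$ is an irreducible hypersurface with multiplicity one. If $H=AB$ has order at most $1$, then $A$ and $B$ can be replaced by factors of order at most $1$ with the same divisors. We always make this choice. Two functions of order at most $1$ with the same divisor differ by a factor $ce^{a\cdot\xi}$. See~\cite[Ch.~3]{LG}.

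(F2) Let $A_jB_j\to H\not\equiv0$ locally uniformly in $\C^n$. Along a subsequence, $\dv A_j$ and $\dv B_j$ converge to the divisors of entire functions $A_\infty$ and $B_\infty$ with $H=A_\infty B_\infty$. Convergence means that, near each point and in coordinates for which $H$ has a Weierstrass polynomial, the corresponding Weierstrass polynomials of the factors converge. This follows from Montel's theorem, since these polynomials have bounded roots. The zeros of $A_\infty$ are the limits of zeros of the $A_j$, and likewise for $B_\infty$. We call $A_\infty B_\infty$ a \emph{limit factorization}.

(F3) If a meromorphic function $\rho$ on $\C$ has a simple zero, then the curve $e^w=\rho(z)$ is irreducible. Indeed a loop around this zero permutes the branches of $\log\rho$ transitively.

(F4) Let $Z\subset\C^n$ be an irreducible algebraic hypersurface and let $\ga_1,\dots,\ga_k\in\R^n$ be such that no $\xi\cdot(\ga_i-\ga_j)$, $i\neq j$, is constant on $Z$. Then the functions $e^{\xi\cdot\ga_i}$ are linearly independent over the rational functions on $Z$. Indeed, differentiating a shortest relation $1+\sum r_ie^{f_i}=0$ gives $dr_i/r_i=-df_i$. On a complete curve on which $f_i$ is not constant, the left side has only simple poles and the right side has a multiple one.

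\section{The zeros associated to the edges of $P$}\label{sec_edges}

In Sections~\ref{sec_edges}--\ref{sec_alg} we assume $n\geq2$ and fix a factorization $F=AB$ into entire functions. The zeros of $A$ are said to have \emph{colour} $A$, and those of $B$ colour $B$. We use the same words for limit factorizations. A simple zero has exactly one colour, which is constant along continuous families of simple zeros.

For a proper face $G$ of $P$ and $T>0$, let
\begin{align*}
U_G(T)&=\{\eta\in\R^n:h_G(\eta)-\eta\cdot p>T\text{ for each vertex $p\notin G$ of $P$}\},\\
N_G(T)&=U_G(T)\cap N(P,G).
\end{align*}
The set $N_G(T)$ is convex. If $S$ is an edge, $U_S(T)$ is open and connected, and it contains $U_v(T)$ for both endpoints $v$ of $S$.

\begin{lemma}\label{face}
If $\eta_j\in N_G(T_j)$ and $T_j\to\infty$, then $F(\eta_j+\zeta)/F(\eta_j)\to F_G(\zeta)/F_G(0)$, locally uniformly in $\zeta\in\C^n$.
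\end{lemma}

\begin{proof}
Let $\mu_j$ be the probability measure on $P$ with density proportional to $e^{\eta_j\cdot x}$, and let $v\in G$. The function
\[
s\mapsto s^ne^{-sh_P(\eta_j)}F(s\eta_j)=\int_{s(P-v)}e^{\eta_j\cdot x}dx
\]
is increasing. Differentiating at $s=1$ gives $\int(h_P(\eta_j)-\eta_j\cdot x)\,d\mu_j\leq n$. The integrand is at least $T_j\dist(x,G)/\diam P$, so the measures $\mu_j$ concentrate on $G$. Their densities are constant on the sections of $P$ by translates of the affine hull of $G$. As $P$ is a polytope, the non-empty sections close to $G$ converge to $G$. Thus $\mu_j$ tends weakly to the uniform probability measure on $G$.
\end{proof}

Let $S=[v,v+e]$ be an edge and put $e^*=e/|e|^2$. The divisor of $F_S$ consists of the hyperplanes $\zeta\cdot e=2\pi im$, $m\in\Z\setminus\{0\}$, with multiplicity one. Fix $m$. By Lemma~\ref{face}, if $T$ is large and $\eta\in N_S(T)$, the function $z\mapsto F(\eta+ze^*)$ has exactly one zero in the disc $|z-2\pi im|<1$.

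\begin{definition}
We denote by $c_S(m)$ the colour of this zero, which does not depend on $\eta$. We say that \emph{$S$ has colour $A$} if $c_S(m)=A$ for all but finitely many $m$, and similarly for $B$.
\end{definition}

In any limit factorization given by Lemma~\ref{face} with $G=S$, the whole hyperplane $\zeta\cdot e=2\pi im$ has colour $c_S(m)$. The aim of this section is the following result.

\begin{proposition}\label{nozeros}
If $P$ is not a prism and each edge of $P$ has colour $A$, then $B$ has no zeros.
\end{proposition}

We need a second kind of limit. Let $\xi_0=\eta_0+iu$ be regular and let $\la_j\to+\infty$. Along a subsequence $e^{i\la_ju\cdot p}\to\chi_p$ for each vertex $p$, and \eqref{brion} gives
\begin{equation}\label{raylimit}
\la_j^ne^{-\la_jh_P(\eta_0)}F(\la_j\xi_0+\zeta)\to\sum_{p\text{ vertex of }P_{\eta_0}}\chi_pR_p(\xi_0)e^{\zeta\cdot p}.
\end{equation}
The next lemma transports the colours $c_S(m)$ to these limits.

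\begin{lemma}\label{transport}
Let $S=[v,v+e]$ be an edge and let $\xi_0=\eta_0+iu$ be regular, with $\eta_0\in N(P,S)$. There exist $C,T>0$ with the following properties.
\begin{enumerate}
\item\label{tr1} If $\la$ is large and $|2\pi m-\la u\cdot e|\leq2\pi$, then $F$ has a zero of colour $c_S(m)$ within distance $C$ of $\la\xi_0$.
\item\label{tr2} If $S$ has colour $A$, then, in each limit factorization of \eqref{raylimit}, $B_\infty$ has no zeros in the tube over $U_S(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\xi_0\cdot e=iu\cdot e\neq0$. Choose $\eta_1\in\relint N(P,S)$ orthogonal only to the edges parallel to $e$. By \eqref{edgeR}, all quotients $R_p/R_v$ are holomorphic near $\eta_1$, and $r=-R_{v+e}/R_v$ satisfies $r(\eta_1)=1$. The point $\xi_0+s\eta_1$ is regular for all but finitely many $s\in\C$. Let $s$ run along a path in $\{\re s\geq0\}$ which starts at $0$, avoids these values and eventually follows the positive real axis. Write $r(\xi_0+s\eta_1)=e^{\theta(s)}$, with $\theta$ continuous and $\theta(\infty)=0$.

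The quotients $R_p/R_v$ are homogeneous of degree $0$, and they are continuous near the closure of the path $\xi_0+s\eta_1$ in projective space. Moreover $\re(\xi_0+s\eta_1)\in N(P,S)$. Hence, for $\xi=\la(\xi_0+s\eta_1)+\zeta$ with $\re\zeta\in U_S(T)$, formula \eqref{brion} gives
\begin{equation}\label{binomial}
\Big|\frac{F(\xi)}{R_v(\xi)e^{\xi\cdot v}}-1+e^{\theta(s)+i\la u\cdot e+\zeta\cdot e}\Big|\leq\big(C_0e^{-T}+o(1)\big)\max\{1,|e^{\zeta\cdot e}|\}.
\end{equation}
Here $C_0$ depends only on the path, and $o(1)\to0$ as $\la\to\infty$, uniformly in $s$ and in bounded $\zeta$.

Write $\zeta=\zeta_0+ze^*$ with $\zeta_0\cdot e=0$, and assume $\re\zeta_0\in U_S(T_0)$, where $T_0$ is a large constant. Let $\zeta_0$ and $2\pi m-\la u\cdot e$ stay bounded and let $\la$ be large. By \eqref{binomial} and Rouch\'e's theorem, $F(\xi)$ has exactly one zero $z(s)$ in the disc
\begin{equation}\label{disc}
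|\theta(s)+i\la u\cdot e+z-2\pi im|<1.
\end{equation}
This zero is simple and continuous in $s$, so its colour is constant. Let $s\to+\infty$, with $\la$ fixed, and apply Lemma~\ref{face} to the points $\la s\eta_1$. The points $\la\xi_0+\zeta_0+z(s)e^*$ approach the hyperplane of index $m$, so that the colour is $c_S(m)$. Taking $s=0$ proves~\eqref{tr1}.

If $T$ is large enough, \eqref{binomial} also shows that any zero with $s=0$, $\zeta$ bounded, $\re\zeta\in U_S(T)$ and $\la$ large satisfies \eqref{disc} for some $m$. Then $|\re z|\leq|\theta(0)|+1$, and therefore $\re\zeta_0\in U_S(T_0)$. So this zero is simple and has colour $c_S(m)$. Since $|m|\to\infty$ with $\la$, this proves~\eqref{tr2}.
\end{proof}

The following lemma is a form of Kronecker's criterion for rationality.

\begin{lemma}\label{hankel}
Let $\phi(x,z)$ be entire in $\C^k\times\C$ and of order at most $1$ in $z$, with $\phi(\cdot,0)\not\equiv0$. Assume that $\phi(x,\cdot)$ has finitely many zeros for almost all $x\in\R^k$. Then there are entire functions $q_0,\dots,q_d$, not all zero, such that $\Psi(x,z)=\sum_jq_j(x)z^{-j}$ vanishes at all zeros of $\phi$ with $z\neq0$. If $\phi(x,z)=B(zx)$, the $q_j$ can be chosen to be homogeneous polynomials of distinct degrees.
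\end{lemma}

\begin{proof}
When $\phi(x,0)\neq0$, let $z_1,z_2,\dots$ be the zeros of $\phi(x,\cdot)$ and put $s_l(x)=\sum_iz_i^{-l}$ for $l\geq2$. By Hadamard's theorem, $-s_l/l$ is the coefficient of $z^l$ in $\log\phi(x,z)$, so $s_l$ is meromorphic. For some $d$, there are at most $d$ zeros for all $x$ in a subset of $\R^k$ of positive measure. There the matrix $(s_{l+j})_{l\geq2,\,0\leq j\leq d}$ has rank at most $d$. Thus its minors of order $d+1$ vanish identically, and there is a non-trivial relation $\sum_jq_js_{l+j}=0$, valid for all $l\geq2$. We take the $q_j$ entire and divisible by $\phi(\cdot,0)$.

The relation says that the meromorphic function $t\mapsto\sum_i\Psi(x,z_i)z_i^{-2}(1-t/z_i)^{-1}$ has zero Taylor series. Its residues vanish, and so $\Psi(x,z_i)=0$. If $\phi(x,z)=B(zx)$, then $s_l$ is a homogeneous polynomial of degree $l$, and it suffices to take a non-zero homogeneous component of a polynomial relation.
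\end{proof}

\begin{proof}[Proof of Proposition~\ref{nozeros}]
Let $u\in\R^n$ be regular. We claim that $z\mapsto B(zu)$ has finitely many zeros. By \eqref{brion} they lie in a vertical strip. If there are infinitely many, we may assume, after possibly replacing $u$ with $-u$, that the imaginary parts $\la_j$ of some of them tend to $+\infty$. A limit factorization of \eqref{raylimit}, with $\xi_0=iu$, then has a factor $B_\infty$ with a zero. By Lemma~\ref{transport}, $1/B_\infty$ is holomorphic in the tube over $U=\bigcup_SU_S(T)$, for large $T$. The set $U$ is connected, since the graph of $P$ is. It contains a translate of $\inte N(P,v)$ for each vertex $v$, so its convex hull is $\R^n$. By Bochner's tube theorem~\cite[Th.~2.5.10]{H}, $1/B_\infty$ extends to the tube over the convex hull, that is, to $\C^n$. This contradiction proves the claim.

By Lemma~\ref{hankel}, the non-zero polynomial $\sum_jq_j$ vanishes at all zeros of $B$. Hence, if $B$ has a zero, $F$ vanishes on an irreducible algebraic hypersurface $Z$. We have $0\notin Z$, since $F(0)>0$.

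Suppose that no $\xi\cdot e$, with $e\in\R^n\setminus\{0\}$, is constant on $Z$. Then each $R_v$ vanishes on $Z$, by (F4). As $R_v$ is homogeneous, $Z$ is a cone, which contradicts $0\notin Z$. Therefore $Z=\{\xi\cdot e=c\}$ for some real $e$ and some $c\neq0$. In the coordinates \eqref{graphs} this means that $\int_Qe^{\eta\cdot y}(e^{c\psi(y)}-e^{c\varphi(y)})\,dy=0$ for all $\eta$. So $e^{c(\psi-\varphi)}=1$, the function $\psi-\varphi$ is constant, and $P$ is a prism.
\end{proof}

\section{The irreducibility problem for polygons}\label{sec_polygons}

\begin{proposition}\label{polygon}
If $n=2$ and $P$ is not a parallelogram, then $F$ is irreducible.
\end{proposition}

\begin{proof}
Given an edge $S$, after an affine transformation we may assume
\[
P=\{(x,t):0\leq t\leq1,\ \varphi(t)\leq x\leq\psi(t)\},\qquad S=[0,1]\times\{0\},
\]
and that the top face of $P$ is $[0,b]\times\{1\}$, with $b\geq0$. Put $\ell=\psi-\varphi$ and
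\[
\kappa(z,t)=\frac{e^{z\psi(t)}-e^{z\varphi(t)}}{z},\qquad\alpha(z)=\kappa(z,0)=\frac{e^z-1}{z}.
\]
Then $F(z,w)=\int_0^1\kappa(z,t)e^{wt}dt$. Integrating by parts we obtain, as $|w|\to\infty$ and locally uniformly in $z$,
\begin{equation}\label{parts}
wF(z,w)=\kappa(z,1)e^w-\alpha(z)+\frac1w\sum_tJ_t(z)e^{wt}+O\Big(\frac{1+|e^w|}{|w|^2}\Big).
\end{equation}
Here $t$ runs over the heights of the vertices, and $J_t(z)$ is the jump at $t$ of $\pa\kappa/\pa t=\psi'e^{z\psi}-\varphi'e^{z\varphi}$, extended by zero outside $[0,1]$.

If $b>0$, let $\beta=\kappa(\cdot,1)$ and $\omega(w)=e^w$. If $b=0$, let $\beta=1$ and $\omega(w)=-\ell'(1)e^w/w$, noting that $\ell'(1)\neq0$. In both cases
\begin{equation}\label{rough}
wF(z,w)=\beta(z)\omega(w)-\alpha(z)+o(1+|\omega(w)|).
\end{equation}
Fix $m\neq0$, and consider the set $W$ of those $w$ such that $|\omega(w)|<\varepsilon$ and either $|\im w|>\rho$ or $\re w<-\rho$. If $\varepsilon$ is small and $\rho$ is large, then for $w\in W$ the function $F(\cdot,w)$ has exactly one zero $z_m(w)$ in $|z-2\pi im|<1$. The set $W$ is connected, because it is stable under translations to the left and contains a left half-plane. Hence $z_m(w)$ has colour $c_S(m)$ for all $w\in W$.

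We now choose $S$. If $P$ is not centrally symmetric, we choose it so that $b<1$. Otherwise $b=1$, and we choose $S$ so as to maximize the product of its length and of the width of $P$ in the direction orthogonal to it.

\begin{claim}\label{finite}
After possibly exchanging $A$ and $B$, the function $B(z,\cdot)$ has finitely many zeros for each $z\in\R$.
\end{claim}

\emph{Case 1: $b<1$.} We may assume $c_S(1)=A$. Suppose that $B(z_0,w_j)=0$, with $z_0$ real and $|w_j|\to\infty$. By \eqref{rough}, $\omega(w_j)$ tends to $\omega_0=\alpha(z_0)/\beta(z_0)\neq0$. Hence $|\im w_j|\to\infty$ and
\[
w_jF(z,w_j+w)\to\omega_0\beta(z)e^w-\alpha(z).
\]
The divisor of the limit consists of the curve $\omega_0e^w=\alpha(z)/\beta(z)$, with multiplicity one, and of the lines on which $z$ is a common zero of $\alpha$ and $\beta$. Since $\beta(2\pi i)\neq0$, the curve is irreducible by (F3), so in a limit factorization it has exactly one colour. It is the only component through $(z_0,0)$, so this colour is $B$. On the other hand, for a fixed negative $w$ with $|w|$ large, it is the only component through the limit points of $(z_1(w_j+w),w)$, which have colour $A$. This is a contradiction.

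\emph{Case 2: $b=1$.} For large $|k|$, let $\delta(k)$ be the colour of the simple zero of $F(0,\cdot)$ near $2\pi ik$. If $w_j=2\pi ik_j$ and $|k_j|\to\infty$, then \eqref{parts} gives, along a subsequence,
\begin{equation}\label{node}
f_j(z,w):=(w_j+w)F(z,w_j+w)=\alpha(z)(e^w-1)+w_j^{-1}\big(g(z,w)+o(1)\big),
\end{equation}
where $g=\lim_j\sum_tJ_t(z)e^{(w_j+w)t}$. In a limit factorization the line $w=0$ has colour $\delta(k_j)$, for large $j$, and the line $z=2\pi im$ has colour $c_S(m)$. For real $z$, the large zeros of $F(z,\cdot)$ approach $2\pi i\Z$. Thus the claim follows if $\delta(k)$ is constant for large $|k|$. We assume that $\delta$ takes each value infinitely often, and seek a contradiction.

Let $\delta(k_j)\neq c_S(m)$ for all $j$, and put $p=(2\pi im,0)$. Near $p$, the zero sets of the two factors of $f_j$ are graphs $z=a_j(w)$ and $w=b_j(z)$ which converge to the two lines through $p$. By Rouch\'e's theorem they meet at points $p_j\to p$, where $f_j$ and $\nabla f_j$ vanish. The point $p$ is a zero and a non-degenerate critical point of $\alpha(z)(e^w-1)$. Hence \eqref{node} gives first $|p_j-p|=O(1/|w_j|)$ and then $g(p)=0$. Now
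\[
\sum_tJ_t(2\pi im)e^{2\pi ikt}=\sum_v\mu_v\big(1-e^{2\pi i(mv_1+kv_2)}\big),
\]
where $v=(v_1,v_2)$ runs over the vertices with $0<v_2<1$, and $\mu_v>0$ is the absolute value of the jump of $\psi'$ or of $\varphi'$ at $v$. All terms have non-negative real part. We have therefore proved that, for each such vertex,
\begin{equation}\label{dioph}
\delta(k_j)\neq c_S(m)\text{ and }|k_j|\to\infty\quad\text{imply}\quad\dist(mv_1+k_jv_2,\Z)\to0.
\end{equation}
In particular, $c_S(m)=c_S(m')$ implies $(m-m')v_1\in\Z$.

Let $(1+x,y)$ be the vertex which follows $(1,0)$. Since $P$ is symmetric and is not a parallelogram, $x>0$ and $0<y<1$. For the edge joining these two vertices, the product of length and width is at least $x+y$, because $P$ contains $(1,0)$ and $(0,1)$. The choice of $S$ gives $x+y\leq1$, so $x\notin\Z$. Hence
\begin{equation}\label{alternate}
c_S(m)\neq c_S(m+1)\qquad\text{for }m\neq0,-1.
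\end{equation}
Then $c_S(1)=c_S(3)$, so $2v_1\in\Z$ for each $v$ as above. Each $\delta(k)$ differs from $c_S(1)$ or from $c_S(2)$, so \eqref{dioph} gives $\dist(2kv_2,\Z)\to0$ as $k\to\infty$, that is, $v_2=1/2$. We conclude that $x=y=1/2$ and that $P$ is an affinely regular hexagon.

Change coordinates so that its vertices are $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,1)$. Take $\xi_0=(i,i)$ and $\la_j=2\pi j$ in \eqref{raylimit}. The limit is a multiple of $h(e^{\zeta_1},e^{\zeta_2})$, where
\[
h(X,Y)=X+X^{-1}+Y+Y^{-1}-2XY-2X^{-1}Y^{-1}.
\]
As a quadratic polynomial in $Y$, $Yh$ has coprime coefficients, and its discriminant $(X+X^{-1}-2)(X+X^{-1}+10)$ is not a square. So $h$ is irreducible. One root $Y$ has a simple zero at $X=2$, and a loop around this point lifts to a path on which $\zeta$ increases by $(0,2\pi i)$. By symmetry another loop gives $(2\pi i,0)$. Hence the preimage of the smooth part of $\{h=0\}$ under the exponential map is connected, and $h(e^{\zeta_1},e^{\zeta_2})$ is irreducible. But \eqref{alternate} and Lemma~\ref{transport}\eqref{tr1} show that both $A_\infty$ and $B_\infty$ have zeros. This contradiction proves Claim~\ref{finite}.

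\begin{claim}\label{alledges}
Each edge of $P$ has colour $A$.
\end{claim}

By Claim~\ref{finite} and Lemma~\ref{hankel}, a non-zero function $\Psi=\sum_{j=0}^dq_j(z)w^{-j}$ vanishes at the zeros of $B$ with $w\neq0$. Let $S'$ be an edge not parallel to $S$. If $c_{S'}(m)=B$ for $d+2$ values of $m$, then Lemma~\ref{face} shows that $B(z,\cdot)$ has at least $d+2$ distinct zeros for all $z$ in some open set. This forces $\Psi=0$. So $S'$ has colour $A$.

Next suppose that $c_S(m)=B$, and let $z_0=2\pi im$. As $w\to-\infty$, the point $(z_m(w),1/w)$ tends to $(z_0,0)$ within the zero set of $\Psi$, which is holomorphic in $z$ and $1/w$. Thus $z_m(w)$ is a convergent Puiseux series in $1/w$. We continue it along a large half-circle to the positive real axis. The identity $F(z_m(w),w)=0$ persists, and so does the convergence $z_m(w)\to z_0$.

As $w\to-\infty$, \eqref{parts} gives $w(z_m(w)-z_0)\to z_0\ell'(0)$, because $\alpha'(z_0)=1/z_0$ and $J_0(z_0)=\ell'(0)$. The Puiseux series has the same limit as $w\to+\infty$. In that direction, however, \eqref{parts} gives
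\[
\kappa(z_m(w),1)+w^{-1}J_1(z_m(w))=O(w^{-2}).
\]
If $b=0$ this is absurd, since $\kappa(\cdot,1)=0$ and $J_1=-\ell'(1)\neq0$. If $b>0$, it implies $e^{bz_0}=1$ and $w(z_m(w)-z_0)\to z_0\ell'(1)/b$. Hence the concave function $\log\ell$ has equal derivatives at $0$ and $1$, so it is affine. As $\ell$ is piecewise affine, it is constant and $P$ is a parallelogram, a contradiction. This argument did not use $b\leq1$, so it also applies to the edge opposite to $S$, if there is one. Claim~\ref{alledges} follows.

By Proposition~\ref{nozeros}, $B$ has no zeros.
\end{proof}

\section{From entire factors to exponential polynomials}\label{sec_alg}

Let $\cE$ be the ring of finite sums $H=\sum_\ga r_\ga(\xi)e^{\xi\cdot\ga}$, with \emph{exponents} $\ga\in\R^n$ and non-zero \emph{coefficients} $r_\ga\in\C(\xi)$. It is the group algebra of $\R^n$ over $\C(\xi)$, and it is an integral domain. The \emph{Newton polytope} of $H$ is the convex hull of its exponents. The Newton polytope of a product is the sum of those of the factors. We say that $H$ is \emph{homogeneous of degree $k$} if all its coefficients are.

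\begin{definition}
A \emph{splitting} of $P$ is a factorization of $F_P$ into two entire homogeneous elements of $\cE$ whose Newton polytopes $K$ and $L$ have the following property: whenever $P_\eta$ is an edge, $K_\eta$ or $L_\eta$ is a point. It is \emph{proper} if neither $K$ nor $L$ is a point.
\end{definition}

\begin{proposition}\label{algebraic}
Let $n\geq3$ and assume that $P$ is not a prism. Then each edge of $P$ has a colour. If both colours occur, then $P$ has a proper splitting.
\end{proposition}

The proof requires two lemmas.

\begin{lemma}\label{prism}
In the notation \eqref{graphs}, assume that over each vertex of $Q$ there lies an edge $[v,v+e]$ of $P$, and that $r=-R_{v+e}/R_v$ is the same function for all these edges. Then $P=P_*\oplus[0,e]$ for some polytope $P_*$.
\end{lemma}

\begin{proof}
The concave function $\ell=\psi-\varphi$ equals $1$ at the vertices of $Q$. So $\ell\geq1$, and the directional derivatives $\ell'$ at any vertex $y_0$ are non-negative. By \eqref{edgeR}, for $\eta\in\inte N(Q,y_0)$,
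\[
\frac{\pa r}{\pa z}(\eta,0)=\int_{\cone(Q,y_0)}\ell'(y)e^{\eta\cdot y}dy\Big/\int_{\cone(Q,y_0)}e^{\eta\cdot y}dy\geq0.
\]
The left side is a single rational function of $\eta$, which is thus non-negative almost everywhere in $\R^{n-1}$. It is homogeneous of degree $-1$, hence odd, hence zero. Therefore $\ell'=0$ and, by concavity, $\ell\equiv1$.
\end{proof}

A parallelogram face with vertices $v$, $v+e$, $v+f$ and $v+e+f$ is \emph{split} if $R_vR_{v+e+f}=R_{v+e}R_{v+f}$.

\begin{lemma}\label{twofaces}
Let $n\geq3$ and let $G$ be a two-dimensional face of $P$. If $G$ is a parallelogram, then $c_S=c_{S'}$ for equally oriented opposite edges $S$ and $S'$ of $G$. If $G$ is not a split parallelogram, then all its edges have a colour, and it is the same.
\end{lemma}

\begin{proof}
Fix $\eta\in\relint N(P,G)$ and a limit factorization of $F_G$ along the points $j\eta$, as in Lemma~\ref{face}. Let $S=[v,v+e]$ be an edge of $G$ and let $\eta'\in N_S(T)$, with $T$ large. Then $j\eta+\eta'\in N_S(T)$. So, in the limit, there is a zero of colour $c_S(m)$ in the disc $\{\eta'+ze^*:|z-2\pi im|\leq1\}$. If $G$ is not a parallelogram, $F_G$ is irreducible by Proposition~\ref{polygon}, and all the $c_S(m)$, for all edges of $G$, coincide. If $G$ is a parallelogram, the only component of $\dv F_G$ which meets this disc is $\zeta\cdot e=2\pi im$. Its colour is both $c_S(m)$ and $c_{S'}(m)$.

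Now let $G$ be a parallelogram which is not split, and let $S=[v,v+e]$ and $S''=[v,v+f]$ be adjacent edges. Choose $u\in\R^n$ so that $\xi_0=\eta+iu$ is regular and $R_vR_{v+e+f}\neq R_{v+e}R_{v+f}$ at $\xi_0$. Almost every $u$ will do. Each limit \eqref{raylimit} has the form
\[
e^{\zeta\cdot v}\big(a_{00}+a_{10}e^{\zeta\cdot e}+a_{01}e^{\zeta\cdot f}+a_{11}e^{\zeta\cdot(e+f)}\big),
\]
with non-zero coefficients and $a_{00}a_{11}\neq a_{10}a_{01}$. It is irreducible, by (F3). Hence, for fixed $C$ and large $\la$, only one colour occurs within distance $C$ of $\la\xi_0$. By Lemma~\ref{transport}\eqref{tr1}, $c_S(m)=c_{S''}(k)$ whenever $|2\pi m-\la u\cdot e|\leq2\pi$ and $|2\pi k-\la u\cdot f|\leq2\pi$. We let $\la$ increase continuously, and use all four choices for the signs of $u\cdot e$ and $u\cdot f$. This shows that $c_S(m)$ and $c_{S''}(k)$ take one and the same value for all large $|m|$ and $|k|$.
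\end{proof}

\begin{proof}[Proof of Proposition~\ref{algebraic}]
Suppose that an edge $[v,v+e]$ has no colour, and use the notation \eqref{graphs}. By Lemma~\ref{twofaces}, each two-dimensional face containing this edge is a split parallelogram, whose opposite edge has no colour either. These faces lie over the edges of $Q$ issuing from a vertex. Since the graph of $Q$ is connected, Lemma~\ref{prism} applies and $P$ is a prism. This proves the first assertion. We construct the splitting in three steps.

\emph{Step 1: the logarithm at a vertex.} For a vertex $v$, let $\cE_v\supset\cE$ be the ring of formal series $\sum r_\ga e^{\xi\cdot\ga}$ whose exponents form a locally finite subset of a translate of $\cone(P,v)$. In this ring
\[
F=R_ve^{\xi\cdot v}\exp\Lambda_v,\qquad\Lambda_v=\log\Big(1+\sum_{p\neq v}\frac{R_p}{R_v}e^{\xi\cdot(p-v)}\Big)=\sum_{\ga\neq0}l_v(\ga)e^{\xi\cdot\ga}.
\]
The coefficients $l_v(\ga)$ are homogeneous of degree $0$, and they vanish unless $\ga\in\cone(P,v)$. We claim that, for each $\ga\neq0$ and each closed path in the graph of $P$,
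\begin{equation}\label{cocycle}
\sum\big(l_{v'}(\ga)-l_v(\ga)\big)=0,
\end{equation}
where the sum is over the oriented edges $[v,v']$ of the path which have colour $A$.

It suffices to check this at each regular $u\in\R^n$. Choose $\la_j\to\infty$ with $e^{i\la_ju\cdot p}\to1$ for all vertices $p$. Let $F_\infty=\sum_pR_p(iu)e^{\zeta\cdot p}=A_\infty B_\infty$ be a limit factorization of \eqref{raylimit}, with factors of order at most $1$. Fix $\tau\in\R^n$ orthogonal neither to $\ga$ nor to any edge. For large $T$, in the tube over $U_v(T)$ we have the absolutely convergent expansion
\begin{equation}\label{logsum}
\pa_\tau^2\log A_\infty+\pa_\tau^2\log B_\infty=\sum_{\ga'}(\tau\cdot\ga')^2\,l_v(\ga')(u)\,e^{\zeta\cdot\ga'}.
\end{equation}

Let $S$ be an edge of colour $A$. By Lemma~\ref{transport}\eqref{tr2}, $B_\infty$ has no zeros in the tube over $U_S(T)$. There, by Hadamard's theorem, $\pa_\tau^2\log B_\infty(\zeta)=-\sum_kz_k^{-2}$, where the $z_k$ are the zeros of $z\mapsto B_\infty(\zeta+z\tau)$. Let $\re\zeta$ range over a compact subset of $U_S(T)$. Then the $|z_k|$ are bounded away from $0$. Moreover $|F_\infty(\zeta+s\tau)|$ is bounded away from $0$ for a fixed large $s$, so Jensen's formula shows that there are $O(1+t)$ zeros with $|z_k|\leq t$, uniformly in $\zeta$. Thus $\pa_\tau^2\log B_\infty$ is bounded in tubes over compact subsets of $U_S(T)$. The same holds with $A$ and $B$ exchanged.

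Choose $\eta_v\in U_v(T)$ for each $v$. Let $I_v^A(t)$ and $I_v^B(t)$ be the mean values over $\eta_v+i[-t,t]^n$ of $e^{-\zeta\cdot\ga}\pa_\tau^2\log A_\infty$ and of $e^{-\zeta\cdot\ga}\pa_\tau^2\log B_\infty$. By \eqref{logsum}, their sum tends to $(\tau\cdot\ga)^2l_v(\ga)(u)$ as $t\to\infty$. For a bounded holomorphic function, the derivatives of such a mean with respect to the real part of $\zeta$ are $O(1/t)$, by the Cauchy--Riemann equations. Therefore $I^B_{v'}-I^B_v\to0$ if $[v,v']$ has colour $A$, and $I^A_{v'}-I^A_v\to0$ if it has colour $B$. So $(\tau\cdot\ga)^2$ times the left side of \eqref{cocycle}, evaluated at $u$, is the limit of the sum of $I^A_{v'}-I^A_v$ over the whole path. This sum is zero.

\emph{Step 2: separating the colours.} By \eqref{cocycle} there are functions $l_v^A(\ga)$, homogeneous of degree $0$, whose increments equal those of $l_v(\ga)$ along the edges of colour $A$ and vanish along the edges of colour $B$. We may add to them a function independent of $v$. The vertices with $\ga\notin\cone(P,v)$ are those whose normal cones meet the open half-space $\{\eta\cdot\ga>0\}$. They span a non-empty connected subgraph, on which $l_v(\ga)=0$ and thus $l_v^A(\ga)$ is constant. We normalize this constant to be zero.

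Now $l_v^A(\ga)=0$ unless $\ga\in\cone(P,v)$ and $\ga$ is an exponent of some $\Lambda_p$. Hence
\[
\Lambda_v^A=\sum_\ga l_v^A(\ga)e^{\xi\cdot\ga}\quad\text{and}\quad\Lambda_v^B=\Lambda_v-\Lambda_v^A
\]
belong to $\cE_v$, and their exponents lie in $\cone(P,v)\setminus\{0\}$.

There also exist points $x_v\in\R^n$ and non-zero rational functions $a_v$, homogeneous of degree $0$, such that
\begin{align*}
x_{v'}-x_v&=v'-v,&a_{v'}/a_v&=R_{v'}/R_v&&\text{along the edges of colour $A$,}\\
x_{v'}&=x_v,&a_{v'}&=a_v&&\text{along the edges of colour $B$.}
\end{align*}
Indeed, compatibility needs to be checked only around two-dimensional faces. By Lemma~\ref{twofaces}, such a face either has edges of one colour, or is a split parallelogram whose opposite edges have equal colours. In both cases compatibility is clear.

\emph{Step 3: the factors.} Define, in $\cE_v$,
\[
A_v=a_ve^{\xi\cdot x_v}\exp\Lambda_v^A,\qquad B_v=(R_v/a_v)e^{\xi\cdot(v-x_v)}\exp\Lambda_v^B,
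\]
so that $F=A_vB_v$. If $[v,v']$ has colour $A$, then $B_v$ and $B_{v'}$ have the same leading term and $\Lambda_v^B=\Lambda_{v'}^B$. So these two series coincide, and so do their inverses in $\cE_v$ and in $\cE_{v'}$. Multiplying the inverses by $F$ gives $A_v=A_{v'}$. Edges of colour $B$ are treated in the same way. Thus $A_v=\tilde A$ and $B_v=\tilde B$ do not depend on $v$.

The exponents of $\tilde A$ form a locally finite subset of $\bigcap_v(x_v+\cone(P,v))$. This set is bounded, since $\bigcap_v\cone(P,v)=\{0\}$. Hence $\tilde A\in\cE$, and likewise $\tilde B\in\cE$. Both are homogeneous. If $K$ and $L$ are their Newton polytopes and $P_\eta=[v,v']$, then $K_\eta=[x_v,x_{v'}]$ and $L_\eta=[v-x_v,v'-x_{v'}]$. Exactly one of these is a point, according to the colour of the edge. So neither $K$ nor $L$ is a point when both colours occur.

It remains to remove the poles. Let $h$ be an irreducible factor of a denominator in $\tilde A$ or in $\tilde B$; it is a homogeneous polynomial. Multiply $\tilde A$ and divide $\tilde B$ by a power of $h$, so that the meromorphic function $\tilde A$ has order zero along $\{h=0\}$. Since $F(0)\neq0$, $F$ has order zero there, and therefore so has $\tilde B$. After finitely many such operations both factors are entire.
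\end{proof}

\section{The structure of splittings}\label{sec_split}

\begin{proposition}\label{splitting}
Let $n\geq1$, and let $F=AB$ be a splitting of $P$, with Newton polytopes $K$ and $L$. Then $P=K\oplus L$ and $B$ has degree $-\dim L$.
\end{proposition}

We first introduce leading parts. Let $u\in S^{n-1}$. For a non-zero $r\in\C(\xi)$ write $r(\xi+\la u)=\la^kr^u(\xi)+O(\la^{k-1})$ as $\la\to\infty$, with $r^u\neq0$, and put $\deg_ur=k$. We have $\pa_ur^u=0$. For $H=\sum r_\ga e^{\xi\cdot\ga}\in\cE$, let $\deg_uH=\max_\ga\deg_ur_\ga$, and let $H^u=\sum r_\ga^ue^{\xi\cdot\ga}$, the sum being restricted to the terms which attain the maximum. Since $\cE$ is a domain, $\deg_u$ is additive under products and $H\mapsto H^u$ is multiplicative.

Let $H$ be entire and homogeneous. The denominators of its coefficients are products of real linear forms, because by (F4) poles along any other cone cannot cancel. Moreover $H^u$ is entire. Indeed, choose $\la_j\to\infty$ with $e^{i\la_ju\cdot\ga}\to1$ for all exponents $\ga$. Then $(i\la_j)^{-\deg_uH}H(\xi+i\la_ju)\to H^u(\xi)$ locally uniformly outside finitely many hyperplanes, and hence everywhere, by the maximum principle.

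Let $\Phi_u=F_{P_u}$ if $P_u$ is a facet, and $\Phi_u=0$ otherwise. The divergence theorem gives $(\xi\cdot u)F=\sum_\nu(u\cdot\nu)\Phi_\nu$, where $\nu$ runs over the facet normals. By \eqref{brion} applied to the facets, $\deg_u\Phi_\nu\leq-1$ unless $\nu=\pm u$. Thus $\deg_uF\leq-1$, with equality exactly when $P_u$ or $P_{-u}$ is a facet, and in that case
\begin{equation}\label{leadF}
F^u=\Phi_u-\Phi_{-u}.
\end{equation}
For $H=F$, the next lemma is therefore the formula $n\la_n(P)=\sum_\nu h_P(\nu)\cH^{n-1}(P_\nu)$.

\begin{lemma}\label{mass}
Let $H\in\cE$ be entire and homogeneous of degree $-n$, with $\deg_uH\leq-1$ for all $u$. Then
\[
nH(0)=\sum\pa_uH^u(0),
\]
where the sum is finite and has one term for each pair $\pm u$ with $\deg_uH=-1$.
\end{lemma}

\begin{proof}
Call a fraction \emph{basic} if it has the form $1/(y_1\cdots y_n)$, with $y_1,\dots,y_n$ independent real linear forms. Each coefficient $r$ of $H$ is a linear combination of basic fractions. This is contained in the work of Brion and Vergne~\cite{BV}, and we recall a proof. By partial fractions, $r$ is a combination of monomials $y_1^{k_1}\cdots y_n^{k_n}$ of degree $-n$, in various real bases. A monomial which is not basic has some $k_i\geq0$, so it is annihilated by a power of some $\pa_u$. Hence the sum $r'$ of the non-basic terms is annihilated by a product of such derivatives. On the other hand $r'$, like $r$ and the basic fractions, tends to zero along generic lines in each real direction. Derivatives preserve this property, and each $\pa_u$ is injective on the functions which have it. Thus $r'=0$.

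Put $r^{[u]}(\xi)=\lim_{\la\to\infty}\la\,r(\xi+\la u)$. If $r$ is basic and $u_1,\dots,u_n$ is the basis dual to $y_1,\dots,y_n$, then $r^{[u]}=0$ unless $u$ is parallel to some $u_i$, in which case $r^{[u]}u=r\,y_i\,u_i$. Since $\xi=\sum_iy_i(\xi)u_i$, we obtain
\[
r(\xi)\,\xi=\sum_{\pm u}r^{[u]}(\xi)\,u.
\]
By linearity this holds for all coefficients of $H$. By Euler's identity,
\[
nH+\xi\cdot\nabla H=\sum_\ga(\xi\cdot\ga)r_\ga e^{\xi\cdot\ga}=\sum_{\pm u}\sum_\ga(u\cdot\ga)r_\ga^{[u]}e^{\xi\cdot\ga}=\sum\pa_uH^u.
\]
It remains to evaluate at $\xi=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{splitting}]
We have $P=K+L$. If $K$ or $L$ is a point, the corresponding factor has a single coefficient. This coefficient is homogeneous, entire and non-zero at the origin, hence constant, and the result follows. This covers $n=1$. We argue by induction on $n$ and assume that the splitting is proper. After translations, $0\in\relint K\cap\relint L$, so that $0\in\inte P$. Let $-k$ be the degree of $B$.

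\emph{Step 1: if $P_u$ is a facet, then $\deg_uB\in\{0,-1\}$.} For $t>0$ let $H_t(\xi)=A(\xi)B(t\xi)$. This is an entire element of $\cE$, homogeneous of degree $-n$, with $\deg_uH_t=\deg_uF$ and $H_t^u(\xi)=t^{\deg_uB}A^u(\xi)B^u(t\xi)$. Lemma~\ref{mass} gives
\begin{equation}\label{laurent}
n\la_n(P)=\sum t^{\deg_uB}(\sigma_u+t\sigma'_u),
\end{equation}
where $\sigma_u=\pa_uA^u(0)B^u(0)$, $\sigma'_u=A^u(0)\pa_uB^u(0)$, and the sum has one term for each pair $\pm u$ containing a facet normal. We choose the sign so that $P_u$ is a facet. By \eqref{leadF},
\[
\sigma_u+\sigma_u'=\pa_uF^u(0)=h_P(u)\Phi_u(0)+h_P(-u)\Phi_{-u}(0)>0.
\]
It suffices to prove that $\sigma_u\geq0$ and $\sigma_u'\geq0$. Then there is no cancellation in \eqref{laurent}, each term is independent of $t$, and the assertion follows. We call $u\cdot\ga$ the \emph{height} of an exponent $\ga$, and distinguish three cases.

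\emph{Case 1: $P_{-u}$ is not a facet.} All exponents of $A^uB^u=\Phi_u$ have height $h_K(u)+h_L(u)$. So those of $A^u$ have height $h_K(u)$ and those of $B^u$ have height $h_L(u)$. Hence $\sigma_u=h_K(u)\Phi_u(0)\geq0$ and $\sigma'_u=h_L(u)\Phi_u(0)\geq0$.

\emph{Case 2: $P_{-u}$ is a translate of $P_u$.} Then $A^u(0)B^u(0)=F^u(0)=0$. One of $\sigma_u$ and $\sigma'_u$ vanishes, and the other one is positive.

\emph{Case 3: $P_{-u}$ is a facet which is not a translate of $P_u$.} Let $\Gamma$ be the group generated by the exponents of $A$ and $B$. Write $\Gamma=\Gamma_0\oplus\Gamma_1$, with $\Gamma_0=\Gamma\cap u^\perp$, and let $\mathcal R$ be the group algebra of $\Gamma_0$ over $\C(\xi)$. It is a unique factorization domain. Up to a unit, $F^u=\Phi_+Y^d-\Phi_-$, where $d\geq1$, the variable $Y$ corresponds to an element of a basis of $\Gamma_1$, and the exponents of $\Phi_\pm\in\mathcal R$ are the vertices of a translate of $P_{\pm u}$.

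The elements $\Phi_\pm$ have no repeated factors. Indeed, the Newton polytope of a non-unit factor contributes a segment to some edge of $P_{\pm u}$. So a repeated factor would give a repeated factor of the binomial formed by the two terms on that edge, which is impossible. Furthermore $\Phi_+$ and $\Phi_-$ are not associates, since their Newton polytopes are not translates. Hence some prime divides exactly one of them, exactly once. By Eisenstein's criterion, $F^u$ is irreducible in the group algebra of $\Gamma_1$ over the field of fractions of $\mathcal R$.

Thus one of its two factors, say $B^u$, has all exponents at the same height. Then the heights of the exponents of $A^u$ span the whole width of $P$. So $L$ has width zero in direction $u$, that is, $L\subset u^\perp$. Therefore $\pa_uB^u=0$, $\sigma'_u=0$ and $\sigma_u>0$.

\emph{Step 2: the facets.} Let $P_u$ be a facet. Let $A'$ and $B'$ be the sums of the terms of maximal height in $A^u$ and in $B^u$. They are entire, being limits, as $s\to+\infty$, of normalized translates of $A^u$ and $B^u$ by $su$. By \eqref{leadF}, $A'B'=\Phi_u$. Their Newton polytopes are contained in $K$ and $L$ and have sum $K_u+L_u$, so they equal $K_u$ and $L_u$. Their coefficients are constant in direction $u$. Thus, restricted to $\{\xi\cdot u=0\}$, they form a splitting of the projection of $P_u$ on $u^\perp$, in which $B'$ has degree $-k-\deg_uB$. The induction hypothesis and Step~1 give
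\begin{equation}\label{dims}
\dim K_u+\dim L_u=n-1,\qquad\dim L_u\in\{k-1,k\}.
\end{equation}

\emph{Step 3: conclusion.} There is a facet $P_u$ with $\dim L_u=\min\{\dim L,n-1\}$. If $\dim L=n$, take a facet normal of $L$; otherwise take a facet normal of the projection of $P$ on $L^\perp$. The same holds for $K$. By \eqref{dims},
\[
\min\{\dim K,n-1\}+\min\{\dim L,n-1\}\leq n.
\]
Suppose that one of the two polytopes, say $K$, has dimension $n$. Then $n=2$ or $\dim L=1$.

Let $n=2$. Both $A$ and $B$ have zeros, because on a generic line through the origin each of them is a power of the variable times an exponential sum with at least two terms. So $P$ is a parallelogram, by Proposition~\ref{polygon}. Then $K$ contributes to all four edges, and $L$ is a point, a contradiction.

Let $L=[p,p+e]$, and let $a_\ga$ and $b_\ga$ be the coefficients of $A$ and $B$. In the notation \eqref{graphs}, the face of $P$ over a vertex of $Q$ is an edge of the form $K_\eta+L$. By the definition of splitting, $K_\eta$ is a point $x$. Then $R_{x+p}=a_xb_p$ and $R_{x+p+e}=a_xb_{p+e}$, and the quotient of these functions does not depend on the vertex. By Lemma~\ref{prism} and the cancellation law, $\dim K=n-1$, again a contradiction.

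Therefore $\dim K+\dim L\leq n$, that is, $P=K\oplus L$. On the facets of this direct sum $\dim L_u$ takes both values $\dim L$ and $\dim L-1$. So $k=\dim L$, by \eqref{dims}.
\end{proof}

\section{Proof of the main theorem and of its consequences}\label{sec_main}

\begin{proof}[Proof of Theorem~\ref{main}]
The transform of a convex set of positive dimension has zeros, by (F1), since it is not of the form $ce^{a\cdot\xi}$. Hence the transform of a non-trivial direct sum is reducible.

Let $P$ be directly indecomposable. For $n=2$ we use Proposition~\ref{polygon}. Let $n\geq3$ and $F=AB$. By Proposition~\ref{splitting}, $P$ has no proper splitting. As $P$ is not a prism, Proposition~\ref{algebraic} shows that all its edges have the same colour. By Proposition~\ref{nozeros}, one of the two factors has no zeros.
\end{proof}

We can now list the components of $\dv F_P$ for any $P=P_1\oplus\dots\oplus P_s$ with directly indecomposable summands. A segment with edge vector $e$ contributes the hyperplanes $\xi\cdot e=2\pi im$, $m\neq0$. A summand of dimension at least two contributes one irreducible hypersurface, $\dv F_{P_i}$. This is not a hyperplane, since it meets a generic line through the origin infinitely often. It determines $P_i$ up to translations. Indeed, an identity $F_{P_i}=ce^{a\cdot\xi}F_{P_i'}$ forces $a$ to be real, because both transforms are positive on $\R^n$.

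\begin{proof}[Proof of Theorem~\ref{phase}]
Sufficiency is clear. Let $H(\xi)=\langle f,e^{\xi\cdot x}\rangle$, and let $Z^*$ be the image of a divisor $Z$ under $\xi\mapsto-\bar\xi$. By analytic continuation, $H(\xi)\overline{H(-\bar\xi)}=F_P(\xi)F_{-P}(\xi)$, and so
\[
\dv H+(\dv H)^*=\dv F_P+(\dv F_P)^*.
\]
Hence $\dv H$ is obtained from $\dv F_P$ by replacing some components $Z$ with $Z^*$. The hyperplanes listed above satisfy $Z^*=Z$, and $(\dv F_{P_i})^*=\dv F_{-P_i}$. Thus $\dv H=\dv F_{P'}$, with $P'=(\pm P_1)\oplus\dots\oplus(\pm P_s)$. By (F1), $H=ce^{a\cdot\xi}F_{P'}$. The factor $ce^{a\cdot\xi}$ has modulus one on $i\R^n$, so $|c|=1$ and $a$ is real.

If $g_X=g_P$, then $g_P(x-x')>0$ for any two density points $x$ and $x'$ of $X$. So $X$ is essentially bounded, and the above applies to $f=1_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cross}]
The function $g_{K,L}=1_K\ast1_{-L}$ has support $K-L$, integral $\la_n(K)\la_n(L)$ and transform $F_KF_{-L}$. Let $g_{K,L}=g_{K',L'}$. Then (1) holds, and $K'$ and $-L'$ are polytopes, being summands of $K-L$. The components of $\dv(F_KF_{-L})$ which are not hyperplanes determine the summands of dimension at least two, with their multiplicities. Among the hyperplanes of the form $\xi\cdot e=c$, with $e$ fixed, those closest to the origin determine the longest segment parallel to $e$. Subtracting its divisor and iterating, we determine all the segments. This proves (2).

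Conversely, (2) implies that $g_{K',L'}$ is a multiple of a translate of $g_{K,L}$, and then (1) implies equality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) Choose coordinates in which $P=P_1\times\dots\times P_s$, and write $\xi=(\xi_1,\dots,\xi_s)$ accordingly. Each component of $\dv F_K$ avoids the origin and is defined by an equation in a single block $\xi_i$. So $F_K$ has the same divisor as $\prod_iF_K(0,\dots,\xi_i,\dots,0)$. By (F1), the uniform measure on $K$ is a product measure. Thus $K=K_1\times\dots\times K_s$, where $F_{K_i}$ and $F_{P_i}$ have the same zero set. If $P_i$ is a segment, then $K_i$ has the same length. Otherwise $F_{K_i}=ce^{a\cdot\xi_i}F_{P_i}^m$, with $a$ real and $m\geq1$. For $m\geq2$ the right side is the transform of a continuous function, so $m=1$.

(2) Let $\mathcal N_k$ be the set of convex bodies $K$ for which $F_K$ is a product of two entire functions, each with a zero in the ball $|\xi|\leq k$. By (F2), $\mathcal N_k$ is closed in the Hausdorff metric. It is nowhere dense, by Theorem~\ref{main}, because simplicial polytopes other than parallelograms are directly indecomposable and dense. Outside $\bigcup_k\mathcal N_k$ the function $F_K$ is irreducible, and the proof of Theorem~\ref{phase} applies with $s=1$.
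\end{proof}

\section{About non-convex sets in the plane}\label{sec_plane}

This section is independent of the previous ones. The idea is to count the intersections of the boundary of $X$ with its translates.

\begin{proof}[Proof of Theorem~\ref{plane}]
Galerne~\cite{Ga} proves that a set $X$ of finite measure has finite perimeter if $g_X$ is Lipschitz. He also proves that the one-sided derivative of $g_X$ at $0$ in direction $u$ is $-1/2$ times the total variation of $\pa_u1_X$. Thus $X$ has finite perimeter and the same directional variations as $K$.

By the decomposition theorem of Ambrosio, Caselles, Masnou and Morel~\cite{ACMM}, the essential boundary of $X$ is, up to an $\cH^1$-null set, the union of at most countably many rectifiable Jordan curves $\Gamma_i$ whose lengths add up to the perimeter of $X$. Moreover $1_X=\sum_i\varepsilon_i1_{\Omega_i}$ almost everywhere, where $\varepsilon_i=\pm1$ and $\Omega_i$ is the domain bounded by $\Gamma_i$. If $\tau$ denotes the unit tangent vector, the equality of the directional variations reads
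\begin{equation}\label{variation}
\sum_i\int_{\Gamma_i}|\det(u,\tau)|\,d\cH^1=\int_{\pa K}|\det(u,\tau)|\,d\cH^1,\qquad u\in S^1.
\end{equation}

Let $I(x)=\sum_{i,j}\#(\Gamma_i\cap(\Gamma_j+x))$. We apply the area formula to the maps $(p,p')\mapsto p-p'$, and then \eqref{variation} in each variable. With $\nu$ denoting the outer normal of $K$, we get
\begin{equation}\label{crossings}
\begin{aligned}
\int_{\R^2}I(x)\,dx&=\sum_{i,j}\int_{\Gamma_i}\int_{\Gamma_j}|\det(\tau,\tau')|=\int_{\pa K}\int_{\pa K}|\det(\tau,\tau')|\\
&=2\int_{\pa K}h_{DK}(\nu)\,d\cH^1=2\la_2(DK).
\end{aligned}
\end{equation}

The functions $g_{ij}(x)=\la_2(\Omega_i\cap(\Omega_j+x))$ are Lipschitz, and $\|\nabla g_{ij}\|_{L^1}\leq\cH^1(\Gamma_i)\la_2(\Omega_j)$. By the isoperimetric inequality these bounds are summable. Hence $\nabla g_X=\sum\varepsilon_i\varepsilon_j\nabla g_{ij}$ almost everywhere.

Two Jordan curves with at most one common point bound domains which are disjoint or nested. So, if $I(x)\leq1$, each $g_{ij}$ attains its minimum or its maximum at $x$. Thus $\nabla g_X=0$ almost everywhere on $\{I\leq1\}$. On the other hand, $\nabla g_K\neq0$ almost everywhere in $DK$, because $g_K^{1/2}$ is concave there and attains its maximum only at the origin. Therefore $I\geq2$ almost everywhere in $DK$, and \eqref{crossings} forces $I=2$ almost everywhere in $DK$.

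For each $i$ and all small $x\neq0$ we have $0<g_{ii}(x)<\la_2(\Omega_i)$, so $\Gamma_i$ and $\Gamma_i+x$ have at least two common points. If there were two curves, we would have $I\geq4$ near the origin. Hence $X$ coincides, up to a null set, with a single closed Jordan domain. By~\cite[Th.~1.2]{BBD}, a compact planar set which is the closure of its connected interior and has the covariogram of a convex body is convex. By~\cite{AB}, planar convex bodies with equal covariograms differ by a translation or a reflection.
\end{proof}

\end{document}
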